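\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hh}{\mathrm{H}}
\newcommand{\cH}{\check{\mathrm{H}}}
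\newcommand{\cC}{\check{\mathrm{C}}}
\newcommand{\Kos}{\mathrm{K}}
\newcommand{\hb}{\widehat{\beta}}
\newcommand{\shift}{\mathsf{\Sigma}}
\newcommand{\lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\Coker}{\operatorname{Coker}}

\title[Cohomology operators on high syzygies]{Cohomology operators need not commute on high syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A free resolution over a complete intersection carries one chain map of degree $-2$ for each defining equation, and these maps commute up to homotopy. A conjecture of Eisenbud from 1980 predicts that they can be chosen to commute on the minimal resolution of a high syzygy. We prove that the conjecture holds over a given complete intersection if and only if its codimension is at most two. Every complete intersection of larger codimension has a counterexample whose resolution is periodic. It also has a module of complexity three for which no commuting chain maps, of any even degrees, make the cohomology finitely generated. The modules are built by writing the ring as a Tor-independent tensor product. Consequences are given for standard resolutions and for representations of elementary abelian groups.
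\end{abstract}

\maketitle

\section*{Introduction}

Most modules over a singular complete intersection have infinite free resolutions, and these are controlled by an action of a polynomial ring on cohomology. Gulliksen \cite{Gul} discovered the action, and Eisenbud \cite{Eis} realized it by chain maps on the resolution. These chain maps commute up to homotopy, and Eisenbud conjectured that on minimal resolutions they can be made to commute exactly. In this article we settle the asymptotic form of his conjecture.

Let $(Q,\n,k)$ be a regular local ring of dimension $e$, let $f_1,\dots,f_c\in\n^2$ be a regular sequence, and set $R=Q/(f_1,\dots,f_c)$. Given a complex $F$ of free $R$-modules, lift its differential to a sequence $\tilde\del$ of matrices over $Q$ and write $\tilde\del^2=\sum f_i\tilde t_i$. The reductions $t_1,\dots,t_c$ of the $\tilde t_i$ to $R$ form a \emph{system of CI operators} on $F$. The system depends on the lifting. The conjecture says that if $F$ is the minimal free resolution of a finitely generated module, then some truncation $F_{\geqslant n}$ has a system of CI operators that commute pairwise. It is discussed in \cite[Section~9]{AGP}, and is recorded as open, in this form, in \cite[Chapter~5]{EP}.

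\begin{introthm}\label{thmA}
The following conditions are equivalent:
\begin{enumerate}
\item for every finitely generated $R$-module, some truncation of its minimal free resolution has a commuting system of CI operators;
\item $c\leqslant 2$.
\end{enumerate}
If $c\geqslant3$, then there is a maximal Cohen--Macaulay $R$-module whose minimal free resolution is periodic of period two, with all Betti numbers equal to $3\cdot 2^e$, and such that $t_1t_2\neq t_2t_1$ for every system of CI operators on every truncation.
\end{introthm}

The earlier results on high syzygies are positive. Avramov and Buchweitz \cite{AB} described their minimal resolutions in codimension two. In any codimension, Eisenbud and Peeva \cite[Chapter~5]{EP} showed that one generic operator can be made to commute with all the others, which gives the conjecture when $c=2$ and $k$ is infinite. Thus (2)$\Rightarrow$(1) is in substance known; we include a short proof that works for every residue field. The new assertion is that the conjecture fails in all the remaining cases.

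Our construction resembles the method of Ferraro, Gheibi, Jorgensen, Packauskas and Pollitz \cite{FGJPP}. They model a Tor-independent tensor product by tensoring models of the factors. Each factor keeps its own variables, and so the homotopy Lie algebra and the Poincar\'e series decompose. The ring $R$ is such a product in many ways, and in this case the models go back to Tate \cite{Tate}. We use this product structure of $R$ twice. The derivations attached to different factors commute exactly, so they can be substituted into a complex over a polynomial ring to produce complexes over $R$. Tor-independence then bounds the Betti numbers of these complexes over a tensor factor of $R$. Commuting operators on a \emph{minimal} resolution would force larger Betti numbers than the bound allows.

Section~\ref{s:prelim} collects background, and Section~\ref{s:tor} contains the construction. Theorem~\ref{thmA} is proved in Section~\ref{s:pairs}. In Section~\ref{s:arbitrary} we ask whether the conjecture can be repaired by passing to powers of the operators, or by using other operators altogether. Call chain maps $\theta_1,\dots,\theta_r$ of negative even degrees on a minimal complex $F$ a \emph{noetherian family} if $\Hom_R(F,k)$ is a finitely generated module over the $k$-algebra generated by the induced maps. A system of CI operators is an example, and so is any family of positive powers of its members.

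\begin{introthm}\label{thmB}
If a finitely generated $R$-module has complexity at most two, then some truncation of its minimal free resolution has a commuting noetherian family. If $c\geqslant 3$, then there is a maximal Cohen--Macaulay $R$-module of complexity three for which no truncation of the minimal free resolution has one.
\end{introthm}

The obstruction behind Theorem~\ref{thmB} involves only the ranks of the modules in a complete resolution. Section~\ref{s:apps} gives consequences of both theorems, and a numerical example.

\section{Free complexes and cohomology operators}\label{s:prelim}

We keep the rings $Q$ and $R$ of the introduction, and write $\m$ for the maximal ideal of $R$. Brackets denote graded commutators, and a chain map is a homogeneous map $a$ with $[\del,a]=0$. For any map $\del$ of odd degree and any homogeneous map $a$ one has
\begin{equation}\label{e:square}
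[\del,[\del,a]]=[\del^2,a]\,.
\end{equation}

\begin{chunk}\label{c:free}
By a \emph{free complex} we mean a complex $F$ of finitely generated free $R$-modules with $F_j=0$ for $j\ll0$ and $\hh_j(F)=0$ for $j\gg0$. It is \emph{minimal} if $\del F\subseteq\m F$. Every free complex is the direct sum of a contractible complex and a minimal one, which we call its \emph{minimal part}.

If a local ring $P$ maps onto $R$, set $\beta^P_j(F)=\dim_k\Ext^j_P(F,k)$. We write $\beta_j(F)$ when $P=R$. The \emph{complexity} of $F$ is the least $d\geqslant0$ with $\beta_j(F)=O(j^{d-1})$.

The \emph{truncation} $F_{\geqslant n}$ is the quotient of $F$ by the subcomplex $F_{<n}$. Each endomorphism of $F$ of negative degree induces one of $F_{\geqslant n}$. If $F$ is minimal and $n\gg0$, then $F_{\geqslant n}$ is, up to a shift, the minimal free resolution of the maximal Cohen--Macaulay module $\Coker\del_{n+1}$. It therefore suffices to construct our counterexamples as minimal free complexes.
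\end{chunk}

\begin{chunk}\label{c:ci}
The following facts are proved in \cite[Section~1]{Eis}. CI operators are chain maps. Up to homotopy, they are independent of the lifting and commute with all chain maps between free complexes. Hence $\Ext_R(F,k)$ is a graded module over
\[
\cS=k[\chi_1,\dots,\chi_c]\,,\qquad |\chi_i|=2\,,
\]
where $\chi_i$ acts by $\Hom_R(t_i,k)$, and this module depends only on the homotopy type of $F$. It is finitely generated by Gulliksen's theorem \cite{Gul}; see \cite[Section~9.1]{IFR}. Its Krull dimension is the complexity of $F$.

Chain maps homotopic to a system of CI operators again form such a system. Indeed, replacing $\tilde\del$ by $\tilde\del+\sum f_i\tilde h_i$ replaces $t_i$ by $t_i+[\del,h_i]$.
\end{chunk}

\begin{chunk}\label{c:stable}
Let $F$ be a free complex, and let $\Omega^mk$ be the $m$th syzygy of $k$. Since $R$ is Gorenstein, $\Ext^i_R(F,R)=0$ for $i\gg0$. By dimension shifting, for each $j\in\ZZ$ the number
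\[
\hb_j(F)=\operatorname{length}_R\Ext_R^{j+m}(F,\Omega^mk)
\]
is independent of $m$ for $m\gg0$. These \emph{stable Betti numbers} are the ranks in a minimal complete resolution of $F$, but we need only the definition. It shows that they are unchanged by truncation and by homotopy equivalence, that they are subadditive on short exact sequences of free complexes, and that $\hb_j(\shift^bF)=\hb_{j-b}(F)$, where $\shift$ is the shift.
\end{chunk}

\begin{chunk}\label{c:cech}
Let $B$ be a noetherian ring, and let $D$ be a finitely generated graded module over a polynomial ring $B[\theta_1,\dots,\theta_r]$ whose variables have positive degrees. We write $\cC(D)$ for the \v{C}ech complex
\[
\bigoplus_i D_{\theta_i}\longrightarrow\bigoplus_{i<l}D_{\theta_i\theta_l}\longrightarrow\cdots\longrightarrow D_{\theta_1\cdots\theta_r}\,,
\]
placed in positions $0,\dots,r-1$, and $\cH^i(D)$ for its cohomology. We use three standard facts about graded local cohomology. The first is Serre's vanishing theorem; for the other two see \cite[Theorems~3.5.7 and~4.4.3]{BH}.
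\begin{enumerate}
\item For $j\gg0$ the sequence $0\to D^j\to\cC^0(D)^j\to\cdots\to\cC^{r-1}(D)^j\to0$ is exact.
\item If $B=k$, then $\cH^i(D)=0$ whenever $i$ is at least the Krull dimension of $D$.
\item If $B=k$, there is a unique quasi-polynomial $b$ with $b(j)=\dim_kD^j$ for $j\gg0$, and
\[
b(j)=\sum_i(-1)^i\dim_k\cH^i(D)^j\qquad\text{for all }j\in\ZZ\,.
\]
\end{enumerate}
\end{chunk}

\section{Tor-independent factors}\label{s:tor}

This section produces free complexes with prescribed cohomology, together with filtrations that bound their Betti numbers.

\begin{notation}\label{n:factors}
For $J\subseteq\{1,\dots,c\}$ set $Q_J=Q/(f_i: i\in J)$. If $J'$ is a second subset, then the $f_i$ with $i\in J'\smallsetminus J$ form a regular sequence on both $Q_{J\cap J'}$ and $Q_J$. Hence $Q_J$ and $Q_{J'}$ are Tor-independent over $Q_{J\cap J'}$, with tensor product $Q_{J\cup J'}$.
\end{notation}

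\begin{chunk}\label{c:tate}
Choose generators $x_1,\dots,x_e$ of $\n$, and write $f_i=\sum_la_{il}x_l$ with $a_{il}\in\n$. Let $\tilde T_J$ be the $Q$-algebra on exterior variables $\xi_1,\dots,\xi_e$ of degree one and divided power variables $y_i$ of degree two, for $i\in J$. Define derivations $\tilde\del$ and $\tau_i$ by
\[
\tilde\del\xi_l=x_l\,,\qquad \tilde\del y_i^{(m)}=\Big(\sum_la_{il}\xi_l\Big)y_i^{(m-1)}\,,\qquad \tau_iy_i^{(m)}=y_i^{(m-1)}\,,
\]
with $\tau_i$ vanishing on the other variables and their divided powers. The $\tau_i$ commute with one another and with $\tilde\del$, and
\begin{equation}\label{e:tate}
\tilde\del^2=\sum_{i\in J}f_i\tau_i\,.
\end{equation}
By \cite[Theorem~4]{Tate}, the complex $T_J=Q_J\otimes_Q\tilde T_J$ is the minimal free resolution of $k$ over $Q_J$.
\end{chunk}

\begin{remark}
One has $\tilde T_{J\cup J'}=\tilde T_J\otimes_{\tilde T_{J\cap J'}}\tilde T_{J'}$, and the $\tau_i$ represent a basis of the degree two part of the homotopy Lie algebra of $Q_J$. So \ref{c:tate} is a chain-level analogue, for these rings, of the pullback description of homotopy Lie algebras in \cite{FGJPP}.
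\end{remark}

Let $\Lambda$ be a graded $k$-vector space with Hilbert series $(1+z)^e$.

\begin{lemma}\label{l:G}
Set $G_J=R\otimes_Q\tilde T_J$.
\begin{enumerate}
\item $G_J$ is a minimal free complex. It has the commuting system of CI operators given by $t_i=\tau_i$ for $i\in J$ and $t_i=0$ for $i\notin J$, and
\[
\Hom_R(G_J,k)\cong\Lambda\otimes_kk[\chi_i:i\in J]\,.
\]
\item If $J\cup J'=\{1,\dots,c\}$ and $P=Q_{J'}$, then
\[
\sum_j\beta_j^P(G_J)z^j=\frac{(1+z)^e}{(1-z^2)^{|J\cap J'|}}\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The homology of $G_J=R\otimes_{Q_J}T_J$ is bounded, because $R$ has finite projective dimension over $Q_J$. The other assertions follow from \ref{c:tate}.

(2) Set $Q'=Q_{J\cap J'}$. By \ref{n:factors}, the terms of $T_J$ are Tor-independent of $P$ over $Q'$. Hence $G_J=P\otimes_{Q'}T_J$ represents $P\lotimes_{Q'}k$, and so $k\lotimes_PG_J\simeq k\lotimes_{Q'}k$. The homology of the last complex is read off from $T_{J\cap J'}$.
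\end{proof}

\begin{chunk}\label{c:XL}
Assume $c\geqslant3$, and set $G=G_{\{1,2,3\}}$ and $\cA=\ZZ[\chi_1,\chi_2,\chi_3]$. Letting $\chi_i$ act by $\tau_i$ makes $G$ a DG $\cA$-module. Let $L$ be a \emph{finite semifree} DG $\cA$-module. This means that $L$ has a finite ordered homogeneous basis in which the differential of each element lies in the span of the earlier ones. We grade $L$ cohomologically, and set
\[
X_L=\Hom_{\cA}(L,G)\,.
\]
Constructions of this kind were used by Avramov and Iyengar \cite{AI} to realize support varieties.
\end{chunk}

\begin{lemma}\label{l:XL}
The complex $X_L$ is a free complex with the following properties.
\begin{enumerate}
\item It has a finite filtration by subcomplexes whose successive quotients are the complexes $\shift^{|v|}G$, one for each basis element $v$ of $L$.
\item There is an isomorphism of graded $\cS$-modules
\[
\Ext_R(X_L,k)\cong\Lambda\otimes_k\hh(k\otimes_\ZZ L)\,,
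\]
where $\chi_4,\dots,\chi_c$ act as zero on the right.
\end{enumerate}
\end{lemma}

\begin{proof}
The ordered basis filters $L$ by DG submodules with free quotients of rank one. This gives (1), and shows that $X_L$ is a free complex.

The $Q$-module $\Hom_\cA(L,\tilde T_{\{1,2,3\}})$, with the map $\phi\mapsto\tilde\del\phi-(-1)^{|\phi|}\phi\del^L$, is a lifting of $X_L$. By \eqref{e:tate} the square of this map is $\phi\mapsto\sum_{i\leqslant3}f_i\tau_i\phi$. So the $\tau_i$ induce a system of CI operators on $X_L$, with $t_i=0$ for $i>3$. As $L$ is free of finite rank over $\cA$, there are isomorphisms of DG $\cS$-modules
\[
\Hom_R(X_L,k)\cong L\otimes_\cA\Hom_R(G,k)\cong\Lambda\otimes_k(k\otimes_\ZZ L)\,.
\]
Taking cohomology gives (2).
\end{proof}

Thus $X_L$ always has commuting CI operators. The next two sections show that its minimal part need not.

\section{Pairs of operators}\label{s:pairs}

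In this section $c\geqslant2$. Set $P=Q_{\{3,\dots,c\}}$, so that $R=P/(f_1,f_2)$, and let $\fa$ be the ideal $(\chi_1,\chi_2)$ of $\cS$. The first lemma is the two-variable case of the construction of higher CI operators by Eisenbud, Peeva and Schreyer \cite{EPS}.

\begin{lemma}\label{l:resolution}
Let $F$ be a free complex, and let $(\tilde F,\tilde\del)$ be a lifting of $F$ to $P$, with $\tilde\del^2=f_1\tilde t_1+f_2\tilde t_2$. There is a map $\tilde s$ of degree $-3$ such that
\begin{equation}\label{e:s}
[\tilde\del,\tilde t_1]=f_2\tilde s\,,\qquad[\tilde\del,\tilde t_2]=-f_1\tilde s\,,\qquad[\tilde\del,\tilde s]=[\tilde t_2,\tilde t_1]\,.
\end{equation}
The modules $C_j=\tilde F_j\oplus\tilde F_{j-1}\oplus\tilde F_{j-1}\oplus\tilde F_{j-2}$, with the differential
\[
\begin{pmatrix}
\tilde\del&f_1&f_2&0\\
-\tilde t_1&-\tilde\del&0&-f_2\\
-\tilde t_2&0&-\tilde\del&f_1\\
\tilde s&\tilde t_2&-\tilde t_1&\tilde\del
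\end{pmatrix},
\]
form a free resolution of $F$ over $P$.
\end{lemma}

\begin{proof}
We have $f_1[\tilde\del,\tilde t_1]+f_2[\tilde\del,\tilde t_2]=[\tilde\del,\tilde\del^2]=0$. As $f_1,f_2$ is $P$-regular, there is a map $\tilde s$ satisfying the first two equations. By \eqref{e:square},
\[
f_2[\tilde\del,\tilde s]=[\tilde\del^2,\tilde t_1]=f_2[\tilde t_2,\tilde t_1]\,,
\]
and cancelling $f_2$ gives the third. Multiplying out, and using \eqref{e:s} and the formula for $\tilde\del^2$, shows that the matrix squares to zero.

Projection to the first summand, followed by reduction modulo $(f_1,f_2)$, is a chain map $C\to F$. Filter $C$ and $F$ by the subcomplexes built from $\tilde F_{\leqslant m}$ and $F_{\leqslant m}$. On the $m$th quotient the map is the augmentation onto $F_m$ of the Koszul complex of $f_1,f_2$ on $\tilde F_m$, which is a quasi-isomorphism. The filtrations are finite in each degree, so $C\to F$ is a quasi-isomorphism.
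\end{proof}

\begin{chunk}\label{c:koszul}
For a graded $\cS$-module $W$, let $\soc W$ be the submodule annihilated by $\fa$. Let $\Kos(W)$ be the Koszul complex of $\chi_1,\chi_2$ on $W$, written with
\[
\Kos(W)^j=W^j\oplus W^{j-1}\oplus W^{j-1}\oplus W^{j-2}
\]
and differential $\delta(w,v_1,v_2,v)=(-\chi_1v_1-\chi_2v_2,\ \chi_2v,\ -\chi_1v,\ 0)$. Set $\kappa_j(W)=\dim_k\hh^j(\Kos(W))$.
\end{chunk}

The next result says that commuting operators force a change of rings spectral sequence to degenerate. Avramov \cite{Obs} introduced the use of such spectral sequences to obstruct extra structure on minimal resolutions; see also \cite[Section~9]{AGP}. Here the obstruction persists in every truncation.

\begin{proposition}\label{p:pair}
Let $F$ be a minimal free complex, set $W=\Ext_R(F,k)$, and assume $\soc W\subseteq\fa W$. If some truncation of $F$ has a system of CI operators with $t_1t_2=t_2t_1$, then
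\[
\beta_j^P(F)=\kappa_j(W)\qquad\text{for }j\gg0\,.
\]
\end{proposition}

\begin{proof}
Let $F'=F_{\geqslant n}$ be the truncation. By \ref{c:ci}, $W'=\Hom_R(F',k)$ is the $\cS$-submodule $W^{\geqslant n}$ of $W$. Hence $\kappa_j(W')=\kappa_j(W)$ for $j\gg0$. Also $\beta^P_j(F')=\beta^P_j(F)$ for $j\gg0$, since $F_{<n}$ has finite projective dimension over $P$. So it suffices to prove $\beta^P_j(F')=\kappa_j(W')$.

Reduce to $P$ the lifting that defines the given operators, and apply Lemma~\ref{l:resolution} to $F'$. Let $s$ be the reduction of $\tilde s$ to $R$, and let $\sigma\colon W'\to W'$ be the map of degree $3$ that it induces. Since $t_1$ and $t_2$ commute, \eqref{e:s} gives $[\tilde\del,\tilde s]=f_1\tilde u_1+f_2\tilde u_2$ for some maps $\tilde u_1,\tilde u_2$. By \eqref{e:square},
\[
f_1[\tilde t_1,\tilde s]+f_2[\tilde t_2,\tilde s]=[\tilde\del^2,\tilde s]=f_1[\tilde\del,\tilde u_1]+f_2[\tilde\del,\tilde u_2]\,.
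\]
As $f_1,f_2$ is regular, it follows that $[t_i,s]=[\del,u_i]$ over $R$, for $i=1,2$. The right-hand side has entries in $\m$, because $F'$ is minimal. Therefore $\sigma$ commutes with $\chi_1$ and $\chi_2$, and so
\begin{equation}\label{e:socle}
\sigma(\soc W')\subseteq(\soc W)^{\geqslant n+3}\subseteq(\fa W)^{\geqslant n+3}\subseteq\fa W'\,.
\end{equation}

The complex $\Hom_P(C,k)$ computes $\Ext_P(F',k)$. It has the same terms as $\Kos(W')$, and up to sign its differential is
\[
\delta'(w,v_1,v_2,v)=\delta(w,v_1,v_2,v)+(\sigma v,0,0,0)\,.
\]
Project the kernels of $\delta$ and $\delta'$ to the last coordinate. The two projections have the same kernel. The image of the first is $\soc W'$. The image of the second is $\{v\in\soc W':\sigma v\in\fa W'\}$, which equals $\soc W'$ by \eqref{e:socle}. So $\delta$ and $\delta'$ have the same rank in each degree, and the two complexes have cohomology of the same dimension in each degree.
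\end{proof}

\begin{theorem}\label{t:periodic}
Assume $c\geqslant3$. Let $L$ be the Koszul complex over $\cA$ on $\chi_1^2,\chi_1\chi_2,\chi_2^2$, and let $F$ be the minimal part of $X_L$. For $j\gg0$ the module $F_j$ has rank $3\cdot2^e$, and $t_3\colon F_{j+2}\to F_j$ is an isomorphism. No truncation of $F$ has a system of CI operators with $t_1t_2=t_2t_1$.
\end{theorem}

\begin{proof}
Let $U$ be the homology of the Koszul complex on the same three elements over $k[\chi_1,\chi_2]$. Write $\varepsilon_1,\varepsilon_2,\varepsilon_3$ for the Koszul generators. The elements generate an ideal of grade two, so $U=U_0\oplus U_1$, where the index is the Koszul degree.

The module $U_0$ has $k$-basis $1,\chi_1,\chi_2$, and its socle is spanned by $\chi_1,\chi_2$. The cycles of Koszul degree one are freely generated by
\[
\zeta_1=\chi_2\varepsilon_1-\chi_1\varepsilon_2\qquad\text{and}\qquad\zeta_2=\chi_2\varepsilon_2-\chi_1\varepsilon_3\,.
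\]
The boundaries are generated by $\chi_1\zeta_1$, $\chi_2\zeta_2$ and $\chi_2\zeta_1+\chi_1\zeta_2$. So $U_1$ has $k$-basis $\zeta_1,\zeta_2,\chi_2\zeta_1$, and its socle is spanned by $\chi_2\zeta_1$. Altogether
\[
\dim_kU=6\,,\qquad\soc U=\fa U\,,\qquad\dim_k\soc U=\dim_kU/\fa U=3\,.
\]
The two outer cohomology groups of the three-term complex $\Kos(U)$ are $\soc U$ and $U/\fa U$, and its Euler characteristic is zero. Hence its total cohomology has dimension $3+6+3=12$.

By Lemma~\ref{l:XL}(2), the module $W=\Ext_R(F,k)$ is $V\otimes_kU$, where $V=\Lambda\otimes_kk[\chi_3]$. For $j\geqslant e$ one has $\dim_kV^j=2^{e-1}$, and $\chi_3\colon V^j\to V^{j+2}$ is bijective. This gives the rank of $F_j$ and, by Nakayama's lemma, the claim about $t_3$. It also shows that $\soc W=\fa W$ and that $\kappa_j(W)=12\cdot2^{e-1}$ for $j\gg0$.

Now apply Lemma~\ref{l:G}(2) with $J=\{1,2,3\}$ and $J'=\{3,\dots,c\}$. It gives $\beta_j^P(G)=2^{e-1}$ for $j\geqslant e$. Since $L$ has rank $8$, Lemma~\ref{l:XL}(1) yields
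\begin{equation}\label{e:gap}
\beta_j^P(F)\leqslant8\cdot2^{e-1}<12\cdot2^{e-1}=\kappa_j(W)\qquad\text{for }j\gg0\,.
\end{equation}
The last assertion now follows from Proposition~\ref{p:pair}.
\end{proof}

We turn to the positive direction; compare \cite{AB} and \cite[Chapter~5]{EP}. The next result holds for all $c$.

\begin{proposition}\label{p:positive}
Let $\theta_1,\theta_2$ be a noetherian family on a minimal free complex $F$. Assume that the two maps have the same degree and commute up to homotopy. For $n\gg0$, the maps induced on $F_{\geqslant n}$ are homotopic to commuting chain maps.
\end{proposition}

\begin{proof}
Let $-q$ be the common degree, so that $q\geqslant2$. The elements of $\Hom_R(F,k)$ annihilated by both induced maps form a finite dimensional space. Choose $n$ so that this space is zero in degrees at least $n$, and replace $F$ by $F_{\geqslant n}$. By duality and Nakayama's lemma, $(\theta_1,\theta_2)\colon F_{j+q}^2\to F_j$ is then surjective for every $j$.

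Write $[\theta_1,\theta_2]=[\del,s]$. For maps $h_1,h_2$ of degree $1-q$, the chain maps $\theta_i'=\theta_i+[\del,h_i]$ satisfy
\[
[\theta_1',\theta_2']=\big[\del,\ s+[\theta_1,h_2]+[h_1,\theta_2']\big]\,.
\]
It therefore suffices to solve $s+[\theta_1,h_2]+[h_1,\theta_2']=0$, that is,
\[
(\theta_1+h_1\del)h_2-\theta_2'h_1=-s+h_2\theta_1-h_1\theta_2-h_1h_2\del\,.
\]
We define $h_1$ and $h_2$ on $F_m$ by induction on $m$. Restrict the equation to $F_m$. The right-hand side, and the maps
\[
\theta_1+h_1\del,\ \ \theta_2'\ \colon\ F_{m-q+1}\longrightarrow F_{m-2q+1}\,,
\]
involve $h_1$ and $h_2$ only on $F_{<m}$. These two maps are congruent to $\theta_1$ and $\theta_2$ modulo $\m$, so together they are surjective. As $F_m$ is free, the equation can be solved for the restrictions of $h_1$ and $h_2$ to $F_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
For $c\leqslant1$ there is nothing to prove. For $c=2$, condition (1) follows from Proposition~\ref{p:positive} and \ref{c:ci}. For $c\geqslant3$, take $F$ as in Theorem~\ref{t:periodic}. By \ref{c:free}, the module $\Coker\del_{n+1}$ has the required properties when $n\gg0$.
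\end{proof}

\section{Operators of arbitrary degree}\label{s:arbitrary}

For the complex of Theorem~\ref{t:periodic}, the single map $t_3$ is a noetherian family. So Theorem~\ref{thmB} needs a different example and a different obstruction. The formula below is modelled on the local cohomology spectral sequence of Greenlees \cite{Gre}, and on the description of stable cohomology by sheaves on projective space in \cite{BW}. The point is that minimality makes the spectral sequence degenerate.

\begin{proposition}\label{p:cech}
Let $\theta_1,\dots,\theta_r$ be a commuting noetherian family on a minimal free complex $F$. Regard $W=\Hom_R(F,k)$ as a graded module over $k[\theta_1,\dots,\theta_r]$. Then
\[
\hb_j(F)=\sum_i\dim_k\cH^i(W)^{j-i}\qquad\text{for all }j\in\ZZ\,.
\]
\end{proposition}

\begin{proof}
The complex $D=\Hom_R(F,R)$ is a DG module over the polynomial ring $R[\theta_1,\dots,\theta_r]$, whose variables have positive cohomological degrees. Since $D/\m D=W$, Nakayama's lemma applied in each degree shows that $D$ is finitely generated as a graded module.

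The differential of $D$ makes $\cC(D)$ a double complex with $r$ columns. Let $C$ be its total complex. Each graded piece of a localization of $D$ is a filtered colimit of free $R$-modules, so $C$ consists of flat $R$-modules. The functors $h^j(N)=\hh^j(C\otimes_RN)$ therefore take short exact sequences of $R$-modules to long exact sequences.

The module $\hh(D)=\Ext_R(F,R)$ is bounded, so it vanishes after inverting any $\theta_i$. Hence every column of $\cC(D)$ is acyclic, and $h^j(R)=0$ for all $j$. It follows that
\begin{equation}\label{e:shift}
h^j(k)\cong h^{j+m}(\Omega^mk)\qquad\text{for all }j\in\ZZ\text{ and }m\geqslant0\,.
\end{equation}

Choose $j_0$ such that the sequence in \ref{c:cech}(1) is exact for all $j\geqslant j_0$. It is a bounded exact complex of flat modules, so it stays exact after tensoring with any $R$-module $N$. Thus the cone of $D\otimes_RN\to C\otimes_RN$ is the total complex of a double complex with $r+1$ columns whose rows in degrees at least $j_0$ are exact. Its cohomology vanishes in degrees at least $j_0+r$. Consequently
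\[
\Ext^j_R(F,N)\cong h^j(N)\qquad\text{for all }j>j_0+r\text{ and all }N\,.
\]
The bound does not depend on $N$. Together with \eqref{e:shift} and \ref{c:stable}, this shows that $\hb_j(F)$ is the length of $h^j(k)$.

Finally, $D\otimes_Rk=W$ has zero differential, because $F$ is minimal. So the only differential on $C\otimes_Rk$ is the \v{C}ech differential, and $h^j(k)=\bigoplus_i\cH^i(W)^{j-i}$.
\end{proof}

For a free complex $F$, let $b_F$ be the quasi-polynomial with $b_F(j)=\beta_j(F)$ for $j\gg0$. It exists by \ref{c:ci} and \ref{c:cech}(3).

\begin{corollary}\label{cor:inequality}
Let $F$ be a minimal free complex of complexity at most three. If some truncation of $F$ has a commuting noetherian family, then
\[
b_F(j)\leqslant\hb_j(F)+\hb_{j+2}(F)\qquad\text{for all }j\in\ZZ\,.
\]
\end{corollary}

\begin{proof}
Truncation changes neither side, so we may assume that the family is defined on $F$. The module $W=\Hom_R(F,k)$ has Krull dimension at most three over $k[\theta_1,\dots,\theta_r]$, since its Hilbert function is $O(j^2)$. By \ref{c:cech}(2) and (3),
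\[
b_F(j)\leqslant\dim_k\cH^0(W)^j+\dim_k\cH^2(W)^j\,.
\]
By Proposition~\ref{p:cech}, the first term is at most $\hb_j(F)$ and the second is at most $\hb_{j+2}(F)$.
\end{proof}

\begin{chunk}\label{c:skew}
Assume $c\geqslant3$, and fix an integer $a\geqslant1$. Let $L(a)$ be the DG $\cA$-module with basis $v_1,v_2,v_3$ in degree $0$ and $w_1,w_2,w_3$ in degree $2a-1$, where $\del v_i=0$ and
\[
\del w_1=\chi_2^av_3-\chi_3^av_2\,,\qquad\del w_2=\chi_3^av_1-\chi_1^av_3\,,\qquad\del w_3=\chi_1^av_2-\chi_2^av_1\,.
\]
This is the middle map of the Koszul complex on $\chi_1^a,\chi_2^a,\chi_3^a$. Let $F(a)$ be the minimal part of $X_{L(a)}$.
\end{chunk}

\begin{theorem}\label{t:arbitrary}
Assume $c\geqslant3$. The complex $F(a)$ has complexity three. For $a\gg0$, no truncation of $F(a)$ has a commuting noetherian family.
\end{theorem}

\begin{proof}
We begin with $G$. By Lemma~\ref{l:G}(1), it has the commuting noetherian family $\tau_1,\tau_2,\tau_3$, and $W=\Hom_R(G,k)$ is $\Lambda\otimes_kk[\chi_1,\chi_2,\chi_3]$. As $e\geqslant c\geqslant3$, the Hilbert series of $W$ is $(1+z)^{e-3}/(1-z)^3$. So $g=b_G$ is a polynomial of degree two, with leading coefficient $\gamma=2^{e-4}$.

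One has $\cH^0(W)=W$ and $\cH^1(W)=0$, and $\cH^2(W)$ vanishes in degrees above $e-6$. Proposition~\ref{p:cech} and \ref{c:cech}(3) read
\[
\hb_j(G)=\dim_kW^j+\dim_k\cH^2(W)^{j-2}\,,\qquad g(j)=\dim_kW^j+\dim_k\cH^2(W)^j\,.
\]
Comparing them gives
\begin{equation}\label{e:stableG}
\hb_j(G)=g(j)\ \text{ for }j\geqslant e-3\,,\qquad\hb_j(G)=g(j-2)\ \text{ for }j<0\,.
\end{equation}

Set $F=F(a)$, and let $\fb$ be the ideal of $k[\chi_1,\chi_2,\chi_3]$ generated by $\chi_1^a,\chi_2^a,\chi_3^a$. By exactness of the Koszul complex, $\hh(k\otimes_\ZZ L(a))$ is a direct sum of two modules. One is generated by the $v_i$, and $v_i\mapsto\chi_i^a$ identifies its part of degree $j$ with the part of $\fb$ of degree $j+2a$. The other is free on the cycle $\sum\chi_i^aw_i$, which has degree $4a-1$. Since $\fb$ has finite colength, Lemma~\ref{l:XL}(2) gives
\begin{equation}\label{e:bF}
b_F(j)=g(j+2a)+g(j-4a+1)\,.
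\end{equation}
In particular, $F$ has complexity three.

By Lemma~\ref{l:XL}(1) and \ref{c:stable}, one has $\hb_j(F)\leqslant3\hb_j(G)+3\hb_{j-2a+1}(G)$. With \eqref{e:stableG} this becomes
\begin{equation}\label{e:stableF}
\hb_j(F)\leqslant3g(j)+3g(j-2a-1)\qquad\text{for }e-3\leqslant j\leqslant2a-2\,.
\end{equation}
For $a\gg0$, both $j=a-2$ and $j=a$ lie in this range. As $a\to\infty$, formulas \eqref{e:bF} and \eqref{e:stableF} yield
\[
b_F(a-2)=18\gamma a^2+O(a)\qquad\text{and}\qquad\hb_{a-2}(F)+\hb_a(F)\leqslant12\gamma a^2+O(a)\,.
\]
So the inequality of Corollary~\ref{cor:inequality} fails at $j=a-2$ when $a$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $F$ be the minimal resolution of a module of complexity at most two. The $\cS$-module $\Ext_R(F,k)$ has Krull dimension at most two. Hence it is finitely generated over $k[\eta_1,\eta_2]$ for some forms $\eta_1,\eta_2\in\cS$ of the same positive degree. These forms are induced by polynomials in the CI operators, and such polynomials commute up to homotopy by \ref{c:ci}. Proposition~\ref{p:positive} now gives the first assertion, since homotopic maps on a minimal complex agree modulo $\m$. The second assertion follows from Theorem~\ref{t:arbitrary} and \ref{c:free}.
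\end{proof}

\section{Applications}\label{s:apps}

The first consequence is that no restriction to a positive complexity rescues the conjecture.

\begin{corollary}\label{cor:complexity}
Assume $c\geqslant3$ and $1\leqslant d\leqslant c$. There is a maximal Cohen--Macaulay $R$-module of complexity $d$ such that no truncation of its minimal free resolution has a commuting system of CI operators.
\end{corollary}

\begin{proof}
Let $F$ be as in Theorem~\ref{t:periodic}, and set $F'=G_{\{1,\dots,d\}}$. Then $F\oplus F'$ has complexity $d$. As $\chi_1$ is a nonzerodivisor on $\Ext_R(F',k)$, the socle hypothesis of Proposition~\ref{p:pair} holds for both $F'$ and $F\oplus F'$. By Lemma~\ref{l:G}(1), the equality in that proposition holds for $F'$. If a truncation of $F\oplus F'$ had commuting CI operators, the equality would hold for $F\oplus F'$ too, and by subtraction for $F$. This contradicts \eqref{e:gap}. Now apply \ref{c:free}.
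\end{proof}

The standard resolutions of Shamash \cite{Sha} and Eisenbud \cite[Section~7]{Eis} have commuting CI operators, but are seldom minimal. One might hope that, for a high syzygy, the minimal resolution sits inside a standard one compatibly with the operators. This is not so.

\begin{corollary}\label{cor:standard}
Assume $c\geqslant3$. Let $N$ be any syzygy of the periodic module in Theorem~\ref{thmA}, and let $F'$ be a free resolution of $N$ with commuting CI operators $t_1',\dots,t_c'$. No injective comparison map $\iota$ from the minimal resolution of $N$ to $F'$ has image stable under $t_1'$ and $t_2'$.
\end{corollary}

\begin{proof}
Otherwise $t_1'$ and $t_2'$ restrict to commuting chain maps $\theta_1,\theta_2$ on the minimal resolution. Let $t_1,\dots,t_c$ be CI operators on that resolution. By \ref{c:ci}, the map $\iota\theta_i=t_i'\iota$ is homotopic to $\iota t_i$ for $i=1,2$. As $\iota$ is a homotopy equivalence, $\theta_i$ is homotopic to $t_i$. By \ref{c:ci} again, $\theta_1,\theta_2,t_3,\dots,t_c$ is a system of CI operators. This contradicts Theorem~\ref{thmA}.
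\end{proof}

For a finite group, Benson and Carlson \cite{BC} construct resolutions, in general not minimal, from tensor products of periodic complexes attached to a system of parameters in cohomology. The next result concerns minimal resolutions.

\begin{corollary}\label{cor:groups}
Let $k$ be a field of characteristic $p>0$, and let $E$ be an elementary abelian $p$-group of rank at least three. There is a finitely generated $kE$-module $M$ with the following property. Suppose $\eta_1,\dots,\eta_r\in\hh^*(E,k)$ have positive even degrees, and that $\hh^*(E,k)$ is finite over the subalgebra they generate. Then their images in $\Ext_{kE}(M,M)$ are not represented by commuting chain maps on any truncation of the minimal resolution of $M$.
\end{corollary}

\begin{proof}
If $E$ has rank $c$, then $kE\cong k[\![x_1,\dots,x_c]\!]/(x_1^p,\dots,x_c^p)$. Let $M$ be the module of complexity three from Theorem~\ref{thmB}. By \cite{Evens}, $\Ext_{kE}(M,k)$ is finitely generated over $\hh^*(E,k)$. So commuting representatives of the $\eta_i$ would form a commuting noetherian family.
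\end{proof}

\begin{example}
Let $R=k[\![x,y,z]\!]/(x^2,y^2,z^2)$, with $k$ any field. The periodic module of Theorem~\ref{thmA} has all Betti numbers equal to $24$. Over $P=k[\![x,y,z]\!]/(z^2)$ its Betti numbers are eventually at most $32$, whereas commuting operators would force them to equal $48$.

In Theorem~\ref{t:arbitrary} one has $g(j)=(j+1)(j+2)/2$, and $a=4$ is large enough. Indeed, for $F=F(4)$, formula \eqref{e:bF} gives $b_F(j)=j^2-4j+136$, so that $b_F(2)=132$. On the other hand, \eqref{e:stableF} gives $\hb_2(F)\leqslant63$ and $\hb_4(F)\leqslant63$.
\end{example}

Our modules arise as high syzygies of complexes, and the construction gives no control over the modules of which they are syzygies. This leaves the following question.

\begin{question}
If $M$ is a cyclic $R$-module, does some truncation of its minimal free resolution have a commuting system of CI operators?
\end{question}

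\begin{thebibliography}{99}

\bibitem{Obs}
L.~L. Avramov, \emph{Obstructions to the existence of multiplicative structures on minimal free resolutions}, Amer. J. Math. \textbf{103} (1981), 1--31.

\bibitem{IFR}
L.~L. Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Progr. Math., vol.~166, Birkh\"auser, Basel, 1998, pp.~1--118.

\bibitem{AB}
L.~L. Avramov and R.-O. Buchweitz, \emph{Homological algebra modulo a regular sequence with special attention to codimension two}, J. Algebra \textbf{230} (2000), 24--67.

\bibitem{AGP}
L.~L. Avramov, V.~N. Gasharov, and I.~V. Peeva, \emph{Complete intersection dimension}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{86} (1997), 67--114.

\bibitem{AI}
L.~L. Avramov and S.~B. Iyengar, \emph{Constructing modules with prescribed cohomological support}, Illinois J. Math. \textbf{51} (2007), 1--20.

\bibitem{BC}
D.~J. Benson and J.~F. Carlson, \emph{Complexity and multiple complexes}, Math. Z. \textbf{195} (1987), 221--238.

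\bibitem{BH}
W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, revised ed., Cambridge Stud. Adv. Math., vol.~39, Cambridge Univ. Press, Cambridge, 1998.

\bibitem{BW}
J.~Burke and M.~E. Walker, \emph{Matrix factorizations in higher codimension}, Trans. Amer. Math. Soc. \textbf{367} (2015), 3323--3370.

\bibitem{Eis}
D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.

\bibitem{EP}
D.~Eisenbud and I.~Peeva, \emph{Minimal free resolutions over complete intersections}, Lecture Notes in Math., vol.~2152, Springer, Cham, 2016.

\bibitem{EPS}
D.~Eisenbud, I.~Peeva, and F.-O. Schreyer, \emph{Tor as a module over an exterior algebra}, J. Eur. Math. Soc. \textbf{21} (2019), 883--896.

\bibitem{Evens}
L.~Evens, \emph{The cohomology ring of a finite group}, Trans. Amer. Math. Soc. \textbf{101} (1961), 224--239.

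\bibitem{FGJPP}
L.~Ferraro, M.~Gheibi, D.~A. Jorgensen, N.~Packauskas, and J.~Pollitz, \emph{The homotopy Lie algebra of a Tor-independent tensor product}, arXiv preprint, September 2021.

\bibitem{Gre}
J.~P.~C. Greenlees, \emph{Commutative algebra in group cohomology}, J. Pure Appl. Algebra \textbf{98} (1995), 151--162.

\bibitem{Gul}
T.~H. Gulliksen, \emph{A change of ring theorem with applications to Poincar\'e series and intersection multiplicity}, Math. Scand. \textbf{34} (1974), 167--183.

\bibitem{Sha}
J.~Shamash, \emph{The Poincar\'e series of a local ring}, J. Algebra \textbf{12} (1969), 453--470.

\bibitem{Tate}
J.~Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. \textbf{1} (1957), 14--27.

\end{thebibliography}

\end{document}
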